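\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\def\oo{\mathcal O}
\def\I{\mathcal I}
\def\W{\mathcal W}
\def\N{\mathcal N}
\def\E{\mathbb E}
\def\ch{\operatorname{ch}}
\def\td{\operatorname{td}}
\def\vd{\operatorname{vd}}
\def\SW{\operatorname{SW}}
\def\Res{\operatorname*{Res}}
\def\RHom{\operatorname{RHom}}
\def\pt{pt}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Existence of semistable sheaves]
{Donaldson invariants, Bott residue formula and the existence of
semistable sheaves on surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

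Let $S$ be a smooth complex projective surface and $H$ an ample divisor.
The moduli space $M_H(r,c_1,c_2)$ of Gieseker semistable sheaves of rank $r$
has, for fixed determinant, the expected dimension
$$\vd=2rc_2-(r-1)c_1^2-(r^2-1)\chi(\oo_S).$$
The first question about this space is whether it is empty. There are
complete answers for special surfaces, such as the plane \cite{D-LP} and
K3 and abelian surfaces \cite{Y}. On an arbitrary surface stable bundles
can be constructed for large $c_2$ \cite{H-L}, \cite{L-Q}. The bound of
\cite{L-Q} depends on $H$ and $c_1$ and grows like $r^3H^2$. By contrast
$\vd\ge0$ only asks that $c_2-\frac{r-1}{2r}c_1^2$ be about $r\chi(\oo_S)$.

Now let $S$ be a minimal surface of general type with $b_1(S)=0$ and
$p_g(S)>0$. We prove an analogue of the existence theorem of
Brill--Noether theory (theorem \ref{main}):
\begin{quote}
{\it For every polarisation, every rank $r\ge 2$ and all Chern classes with
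$\vd\ge0$, the moduli space $M_H(r,c_1,c_2)$ is nonempty.}
\end{quote}
Nothing is assumed to be generic or coprime.

Ellingsrud and G\"ottsche \cite{E-G} compute the Donaldson invariants of
rational surfaces by starting from an empty moduli space, crossing walls, and
evaluating the wall terms with the Bott residue formula. We use the same
tools in the opposite direction. Mochizuki's wall-crossing formula \cite{Mo}
writes a Donaldson invariant as an iterated residue of integrals over Hilbert
schemes of points. If the moduli space is empty, this residue is zero. We
show that it is positive whenever $\vd\ge0$.

In section 3 we evaluate the rank $1$ integrals by the Bott formula. In
section 4 we raise the rank by one. After a change of variables the integrand
becomes holomorphic on a disc, by Noether's inequality, so the residue is its
value at the centre. The result is a sum of $2^{r-1}$ complex numbers. In
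section 5 we show that two of them outweigh all the others, in every rank.

That the invariants are given by such a sum was predicted by Mari\~no and
Moore \cite{M-M}, and in algebraic form in \cite{G-K} and \cite{Go}. The rank
$2$ case is Witten's formula. G\"ottsche, Nakajima and Yoshioka \cite{G-N-Y}
proved it by moving Mochizuki's residue to other poles, and section 4 is built
on their idea. Van Bree, Gholampour, Jiang and Kool \cite{B-G-J-K} used
nonvanishing of Donaldson invariants to produce Azumaya algebras with small
$c_2$, in degree $2$ and conditionally in degree $3$. The rank $1$ integrals
include the Segre series studied in \cite{M-O-P}, \cite{G-M} and \cite{GMC}.
We compute them from Nekrasov's Dyson--Schwinger equation \cite{N}, expanded
as for $\beta$-ensembles \cite{C-E}. The summation over symmetric products of
a canonical curve follows the pattern of \cite{O-P}.

We do not treat irregular surfaces or surfaces with $p_g=0$, because the
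version of Mochizuki's formula that we use excludes them.

\section{Background material}

Throughout, $S$ is a minimal surface of general type with $b_1=0$ and
$p_g>0$. We write $K=K_S$, $\chi=\chi(\oo_S)$ and $\chi(L)=\chi+L(L-K)/2$.
From $K^2\ge1$ and Noether's inequality $K^2\ge2\chi-6$ we get
\begin{equation}\label{noether}
K^2-\chi+2\ge0.
\end{equation}
The only nonzero Seiberg--Witten invariants are $\SW(0)=1$ and
$\SW(K)=(-1)^\chi$ (\cite{Mor} theorem 7.4.1, \cite{C-K}).

\begin{nota}
Let $E$ be an equivariant $K$-theory class on $B\times S$. We write $Ee^m$ for
its twist by a character of weight $m$, and $\ch(E)[f]$ for the sum of the
values of $f$ on its Chern roots. All $\RHom$ are relative to $B$. Let
$v(x)$, $U(x)$ be scalar functions, and let $W(x)$ have values in
$NS(S)\otimes\mathbb C$. With $\partial=d/dx$ and
$\td(\partial)=1-\frac K2\partial+\chi\,\pt\,\partial^2$ we put
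$$\W(E)=\W_{v,W,U}(E)=\exp\Big(-\int_S\ch(E)
\big[\td(\partial)\partial^{-2}v+\partial^{-1}W+U\,\pt\big]\Big).$$
The constants of integration do not matter, and $\W(E\oplus E')=\W(E)\W(E')$.
By Grothendieck--Riemann--Roch, $\W_{v,0,0}(E)$ is the product of $e^{-v}$ over
the Chern roots of $\RHom(\oo,E)$. Similarly $\W_{v,Kv,0}(E)$ is this product
for $E(K)$.
\end{nota}

\subsection{Mochizuki's formula}
The descendents of $E$ are the K\"unneth components of $\ch(E)$.

\begin{defn}\label{rec}
We define linear forms $\<\,\cdot\,\>^s_{\rho,L,N}$ on polynomials $\Pi$ in
the descendents of a class of rank $\rho$, first Chern class $L$ and Euler
characteristic $N$. The parameter $s$ is the mean weight of the class. Let
$\I$ be the universal ideal sheaf on $S^{[n]}\times S$. Put
$$\<\Pi\>^s_{1,L,N}=\int_{S^{[\chi(L)-N]}}\Pi(\I(L)e^s).$$
With $m=s-t$ and $E_1=\I(a)e^m$ put
\begin{multline*}
\<\Pi\>^s_{\rho+1,L,N}=\sum_{a,n}\SW(a)\operatorname{Coeff}_{t^0}\,t^N
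\int_{S^{[n]}}e(\oo(a)^{[n]})\\
\cdot\Big\<\Pi(E_1\oplus E')\,
\frac{e(\RHom(E_1,E'))\,e(\RHom(E',E_1))}{e(\RHom(\oo e^m,E'))}
\Big\>^{s+t/\rho}_{\rho,\,L-a,\,N-\chi+n}.
\end{multline*}
The inner bracket acts on $E'$. The Euler classes are expanded in the
descendents of $E'e^{-s-t/\rho}$.
\end{defn}

By induction, $\<\Pi\>^s$ only sees the part of $\Pi$ of degree
$\vd=\chi-\chi(E,E)$ in the descendents of $Ee^{-s}$. So the sum over $n$ is
finite, and $\<\W\>^s$ is defined for all $v,W,U$ holomorphic near $s$.

\begin{thm}[\cite{Mo} theorem 7.5.2, as stated in \cite{G-K} \S2.1]\label{moch}
Let $r\ge2$. Assume that $M=M_H(r,c_1,c_2)$ contains no strictly semistable
sheaves and has a universal sheaf $\mathcal E$. Let $L$ and $N$ be the first
Chern class and Euler characteristic after twisting by $\oo(kH)$, with $k\gg0$.
If $\Pi$ is invariant under twisting by line bundles, then
$$\int_{[M]^{\rm vir}}\Pi(\mathcal E)=(-1)^{r-1}r\,\<\Pi\>^0_{r,L,N}.$$
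\end{thm}

Definition \ref{rec} is the iterated residue of \cite{G-K}, taken one variable
at a time. For $k\gg0$ all the inequalities between Hilbert polynomials
required there hold, because $a\in\{0,K\}$. If $M$ is empty, the hypotheses
are satisfied and the left hand side is $0$.

\subsection{Subschemes of a curve}
The following lemma lets us compute as if $|K|$ contained a smooth curve.

\begin{lem}\label{curve}
To integrate $e(\oo(K)^{[n]})$ times a polynomial in the descendents of
$\I(K)$ over $S^{[n]}$, one may substitute
$$\ch(\I(K))=1+e^{-\omega}\big(K+(K^2/2-n-\theta)\pt\big),$$
with $\omega,\theta$ of degree $1$, and use the rule
$$\int G(\omega)e^{\theta b(\omega)}
=\operatorname{Coeff}_{\omega^n}G(\omega)(1+\omega b(\omega))^{K^2+1}.$$
\end{lem}
\begin{proof}
Replace $K$ by any divisor class $a$, and the exponent $K^2+1$ by
$g=1+a(a+K)/2$. Both sides are polynomial in $a$, so we can assume that $a$
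is the class of a smooth connected curve $C$. Then
$e(\oo(a)^{[n]})=[C^{[n]}]$. On $C^{[n]}\times S$ we have
$\I(C)=\oo+\oo_C(C-Z)$, where $Z$ is the universal divisor. By \cite{ACGH}
chapter VIII, $Z=\omega+\gamma+n\,\pt$ with $\gamma\in H^1\otimes H^1(C)$,
$\gamma^2=-2\theta\,\pt$ and $\int\omega^{n-k}\theta^k=g(g-1)\cdots(g-k+1)$.
Now apply Grothendieck--Riemann--Roch to $C\subset S$. The class $\gamma$
pushes forward to $0$, since $b_1(S)=0$.
\end{proof}

\subsection{The residue formula}
For parameters $c$ and $Q=\Lambda^2$ we use the double cover
$$x=c+\xi+\xi^*,\qquad \xi^*=Q/\xi,$$
with branch points $x_\pm=c\pm2\Lambda$. For a function $Y$ of $\xi$ put
$Y^*(\xi)=Y(\xi^*)$. The words even and odd refer to this involution. A prime
denotes $d/dx$. We expand a holomorphic function of $x$ as
$$f=f_0+f_++f_-,\qquad f_+(\xi)=\sum_{j\ge1}f_j\xi^j,\qquad f_-=f_+^*,$$
and put
$$B(f,g)=\sum_{j\ge1}jQ^jf_jg_j,\qquad \sigma(f)=\sum_{j\ge1}Q^jf_{2j}.$$
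Products of divisor classes are intersection numbers. Comparing coefficients
gives $jf_j=f'_{j-1}-Qf'_{j+1}$, where $f'_j$ means $(f')_j$, and
\begin{equation}\label{der}
\begin{gathered}
\partial_cf_0=\partial_Q(Qf_1)=f'_0,\qquad \partial_Qf_0=\partial_cf_1=f'_1,\\
(\xi\partial_\xi f_-)(\pm\Lambda)=-Qf'_1\mp\Lambda f'_0,\qquad
f(x_+)+f(x_-)=2f_0+4\sigma(f).
\end{gathered}
\end{equation}
Let $y=x(\eta)$ with $|\eta|>|\Lambda|$, and put $g_y=\log(y-x)$. From
$y-x=\eta(1-\xi/\eta)(1-\xi^*/\eta)$ we get
\begin{equation}\label{log}
\begin{gathered}
(g_y)_0=\log\eta,\qquad (g_y)_-=\log\Big(1-\frac Q{\xi\eta}\Big),\qquad
B(g_y,f)=-f_-(\eta),\\
2\sigma(g_y)=-B(g_y,g_y)=\log(1-Q/\eta^2).
\end{gathered}
\end{equation}

\begin{defn}\label{F}
For an $NS(S)\otimes\mathbb C$-valued function $\varphi$ and scalar functions
$v,p$ put
\begin{align*}
T_L(\varphi;\eta_1,\dots,\eta_k)&=(-Q)^{-\chi(L)}
e^{-\frac12B(\varphi,\varphi)-K\sigma(\varphi)-L\varphi_0}\\
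&\qquad\cdot\prod_j\eta_j^{LK}e^{-K\varphi_-(\eta_j)}
\prod_{i\le j}\Big(1-\frac Q{\eta_i\eta_j}\Big)^{K^2},\\
A_\rho(v,p)&=(-Q)^{-\rho(\rho-1)/2}e^{\frac12B(v,v)+\sigma(v)-p_0-2\sigma(p)}.
\end{align*}
Now let $v,W,U$ be holomorphic near $s$. For small $Q$ define $c,q,Y,P$ by
\begin{equation}\label{data}
\rho(c-s)=Qv_1,\quad q=(-Q)^\rho e^{-v_0},\quad Y=\xi^\rho e^{v_-},\quad
P=\frac{Y-Y^*}{\xi-\xi^*}.
\end{equation}
Then $P$ is a holomorphic function of $x$ and $Q$, equal to $(x-s)^{\rho-1}$
for $Q=0$. By Weierstrass preparation $P=e^{p}\prod_{j=1}^{\rho-1}(x-y_j)$,
with $p=0$ for $Q=0$. We put
$$F=e^{B(U,v)-\rho U_0}A_\rho(v,p)^\chi
\sum\frac{T_L(W-Kp;\eta_1,\dots,\eta_{\rho-1})}{\prod_j(\eta_j-\eta_j^*)^\chi}.$$
The sum runs over the $2^{\rho-1}$ choices of $\eta_j$ with $x(\eta_j)=y_j$.
\end{defn}

The next two sections prove the following formula.

\begin{prop}\label{res}
If $\rho=1$, or if $\rho\ge2$ and $N>(\rho-2)\chi$, then
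$$\<\W\>^s_{\rho,L,N}=(-1)^{\rho-1}\Res_{Q=0}F\,q^N\frac{dq}q.$$
\end{prop}

\begin{rem}\label{poly}
We have $\eta_j=\Lambda(e^{\pm\pi ij/\rho}+O(\Lambda))$. The coefficients of
these series are polynomials in the Taylor coefficients of $v$. So $F$ is
meromorphic at $Q=0$. Both sides of proposition \ref{res} are
$e^{-Nv(s)-LW(s)-\rho U(s)}$ times a polynomial in finitely many Taylor
coefficients of $v,W,U$. It is therefore enough to prove it for polynomials
$v,W,U$ with $v$ small. It then also holds if the coefficients of $W$ and $U$
involve nilpotent classes.
\end{rem}

\section{Application of the Bott residue formula}

In this section we prove proposition \ref{res} for $\rho=1$. We can take
$s=0$. We have to show that
$$Z:=\sum_nq^{n-\chi(L)}\int_{S^{[n]}}\W(\I(L))$$
equals $F$. The two series have the same leading term, so it is enough to
show $\delta\log Z=\delta\log F$, where $\delta=q\partial_q$.

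By \cite{E-G-L} (theorem 4.1 and the proof of theorem 4.2), $\delta\log Z$ is
a universal linear combination of $c_2(S)$, the degree of $\pt$, and the
intersection numbers of $K$, $L$ and the divisors occurring in $W$. The same
is true of $\delta\log F$. Hence we may replace $S$ by an arbitrary smooth
projective toric surface, with equivariant lifts of all these classes.

\subsection{The contribution of a fixpoint}
By the Bott formula $Z$ is a product of contributions of the fixpoints of $S$.
Fix one, with cotangent weights $\epsilon_1,\epsilon_2$. We use the same
letter for a class and for its restriction to this point. Thus
$K=\epsilon_1+\epsilon_2$, and $c_2(S)$ restricts to
$\hbar:=\epsilon_1\epsilon_2$. We write $U$ for $U\,\pt$ and $\chi$ for
$(K^2+\hbar)/12$. So $K,L,W$ have degree $1$ and $\hbar,U,\chi$ have degree
$2$.

Put $V=v+\log(-q)$ and $\log\Phi=V+\td(\partial)^{-1}(W'+U'')$, with the
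equivariant Todd class. Up to a common factor, the monomial ideal of a
partition $\lambda$ contributes
$$(-1)^{|\lambda|}\prod_{\square\in\lambda}\Phi(c_\square)\big/e(T_\lambda),
\qquad c_{(i,j)}=L+i\epsilon_1+j\epsilon_2\quad(i,j\ge0).$$
Let $Z_0$ be the sum of these weights and $\E$ the corresponding average. Put
$$Y_\lambda(x)=\exp\ch(\I_\lambda(L))[\log(x-\cdot)]
=(x-L)\prod_\square\frac{(x-c_\square-\epsilon_1)(x-c_\square-\epsilon_2)}
{(x-c_\square)(x-c_\square-K)},$$
expanded at $x=\infty$. The Dyson--Schwinger equation (\cite{N}, the $A_1$
case in rank one) says that
\begin{equation}\label{DS}
\E\big[Y_\lambda(x+K)+\Phi(x)/Y_\lambda(x)\big]
\quad\text{has no negative powers of }x.
\end{equation}
Indeed, the pole of the second term at a box that can be added to $\lambda$
cancels the pole of the first term for the enlarged partition.

The series $\hbar\log Z_0$ has no poles in the equivariant parameters. This
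follows by induction on the power of $q$. The coefficient of $x^{-1}$ in
(\ref{DS}) expresses $\hbar\,\delta\log Z_0$ through $\Phi\,\E[1/Y_\lambda]$,
and $\Phi$ is divisible by $q$. Moreover $(x-L)\E[1/Y_\lambda]$ is a quotient
of two series $Z_0$ whose $\log\Phi$ differ by a multiple of $\hbar$.
Taylor's formula now gives
$$\E[Y_\lambda^{\pm1}]=\exp(\pm\bar u+\kappa/2+O(\hbar^2)),$$
where $\bar u$ is the mean and $\kappa=O(\hbar)$ the variance of
$\log Y_\lambda$. Decompose $\bar u=u+u_1+u_2+\cdots$ by degree. Modulo
$x^{-2}$ we have $u=\log x$, $u_1=-L/x$ and $u_2=0$.

Dividing by $\hbar$ and summing over the fixpoints turns expressions of degree
$2$ into intersection numbers. The other degrees disappear in the
nonequivariant limit. The coefficient of $x^{-2}$ in $\log Y_\lambda$ is
$-\ch_2(\I_\lambda(L))$. Therefore
\begin{equation}\label{dZ}
-\delta\log Z=\chi-\frac{LK}2+\oint g\,u_2\,dx,\qquad g:=\xi^*-\xi=-x+O(1).
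\end{equation}
Here $\oint$ is $\frac1{2\pi i}$ times the integral over a circle
$|\xi|=\text{const}$, slightly larger than $|\Lambda|$.

\subsection{Solution of the equation}
Since $\Phi=O(q)$, equation (\ref{DS}) and the behaviour at infinity determine
$u,u_1,u_2$ recursively in $q$. For $u_1$ and $u_2$ the equations are linear,
and uniqueness holds even among Laurent series in $q$. So it is enough to
exhibit solutions.

In degree $0$ the solution is $u=\log Y$, with $Y$ as in (\ref{data}). Indeed
$Y=x+O(1/x)$ and $YY^*=e^V$, so that $Y+e^V/Y$ is even. If $V$ is varied by
$f'$, the variation of $u$ at fixed $x$ is $(f_-)'$, because this function
solves the linearized equation. We apply this to $f=\partial_xg_y$ and to
$f=x$. Writing $\psi=u-V/2$, we obtain in degree $2$
$$\kappa=\hbar\,\partial_x\partial_y\log\Big(1-\frac Q{\xi\eta}\Big)\Big|_{y=x}
=-\frac{\hbar Q}{(\xi-\xi^*)^4},
\qquad\text{and}\qquad \delta\psi=g'/2.$$
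Here and below, $\delta$ of a function of $x$ is taken at fixed $x$. The
function $\psi$ is odd modulo $2\pi i$. Put $\varphi=W-Kp$, $b=L-K/2$ and
$$\ell=\log(2\sinh\psi)=p-\tfrac12V+\log(\xi-\xi^*),\qquad
\Theta=\varphi_--\varphi_+-2b\log(\xi/\Lambda).$$

Replace $x$ by $x-K/2$ in (\ref{DS}). Up to degree $2$ we have
$$\log\Phi(x-K/2)=V+(W-KV/2)'+K^2V''/8+U''.$$
The equation then says that $\cosh(\Psi)\,e^{K\bar u'/2+\kappa/2}$ is even and
has no poles at $\xi=\pm\Lambda$, where
$$\Psi=\psi+\Psi_1+\Psi_2=\bar u+K^2u''/8-\tfrac12\log\Phi(x-K/2).$$
We check this on the logarithm. In degree $1$ take
$$u_1=\big(\varphi_--\tfrac K2\log(1-Q/\xi^2)-L\log\xi\big)'.$$
Then $\Psi_1=(\Theta'-K\ell')/2$, and the term of degree $1$ is
$\frac12\Theta'\tanh\psi+KV'/4$. This is even and regular. The term of degree
$2$ is
$$\Psi_2\tanh\psi+\frac{\Psi_1^2}{2\cosh^2\psi}+\frac K2u_1'+\frac\kappa2,
\qquad \Psi_2=u_2+\frac{K^2}8\psi''-\frac{U''}2.$$
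It is even and regular if and only if
\begin{align}
u_2^{\rm ev}&=\tfrac12U''-\tfrac K4(\Theta'\coth\psi)',\label{ev}\\
u_2^{\rm odd}&\equiv-\coth\psi\Big(\frac{\Theta'^2+K^2\ell'^2}{8\cosh^2\psi}
-\frac{K^2}4\ell''+\frac\kappa2\Big)-\frac{K^2}8\psi'',\label{odd}
\end{align}
where (\ref{odd}) is a condition at $\xi=\pm\Lambda$, modulo functions with at
most a simple pole.

Such a $u_2$ exists. The right hand side of (\ref{ev}) is a holomorphic
function $f$ of $x$ plus a rational function with poles at $x_\pm$. Replace
$f$ by $f_0+2f_-$, and add an odd rational function which is bounded at
infinity and has the polar parts (\ref{odd}). Finally add
$(\alpha_0+\alpha_1x)/g$, with constants chosen so that $u_2=O(x^{-2})$.

\subsection{Evaluation of the integral}
The integral $\oint$ of an even form is half the sum of its residues at
$\xi=\pm\Lambda$. We apply this to $g\,u_2^{\rm odd}dx$. Near $x_\pm$ write
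$x=x_\pm+\tau^2$ and, up to additive constants,
$$\psi=a\tau+a_3\tau^3+\cdots,\qquad \ell=\log(a\tau)+\beta\tau^2+\cdots,
\qquad \Theta=\Theta_1\tau+\cdots.$$
We omit the index $\pm$ on $a,\beta,\Theta_1$, and $\sum$ denotes the sum over
the two branch points. From $g'=2\delta\psi$ we get
$g=-2a\,\delta x_\pm\tau+(\frac43\delta a-2a_3\delta x_\pm)\tau^3+\cdots$.
Hence
$$g\coth\psi=-2\delta x_\pm
+\big(\tfrac43\delta\log a-\tfrac23a^2\delta x_\pm\big)\tau^2+\cdots.$$
The bracket in (\ref{odd}) is
$$\frac{5K^2-\hbar}{32\tau^4}
+\frac1{32\tau^2}\Big(\Theta_1^2+K^2(4\beta-a^2)\pm\frac\hbar{2\Lambda}\Big)+O(1),$$
and $\psi''=-a/(4\tau^3)+\cdots$. Half the residue is the coefficient of
$\tau^{-2}$ in $g\,u_2^{\rm odd}$. As $\delta x_+-\delta x_-=4\delta\Lambda$,
we find
\begin{multline}\label{I1}
\oint g\,u_2^{\rm odd}dx=\sum\Big(\frac{\Theta_1^2}{16}+\frac{K^2\beta}4
-\frac{\chi a^2}4\Big)\delta x_\pm\\
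+\frac{\hbar-5K^2}{24}\,\delta\log(a_+a_-)+\frac\hbar8\,\delta\log\Lambda.
\end{multline}

For the even part, integration by parts gives
$\delta\oint U\,du+\frac K2\oint\delta\ell\,d\Theta$. We have
$\delta\ell=\delta p-\frac12-\frac12\sum\delta x_\pm/(x-x_\pm)$,
$\oint d\Theta=-2b$ and $\oint d\Theta/(x-x_\pm)=-\varphi'(x_\pm)$. Since
$\delta\varphi=-K\delta p$, this yields
\begin{multline}\label{I2}
\oint g\,u_2^{\rm ev}dx=\delta\Big(\oint U\,du+\frac K4\sum\varphi(x_\pm)\Big)\\
-\frac12\oint\delta\varphi\,d\Theta+\frac{Kb}2+\frac{K^2}4\sum(\delta p)(x_\pm).
\end{multline}
Three identities turn the sum of (\ref{I1}) and (\ref{I2}) into a total
derivative.

(a) For $D=\frac12B(\varphi,\varphi)+b\varphi_0+b^2\log\Lambda$ we have
$$\delta D=-\frac12\oint\delta\varphi\,d\Theta+\frac1{16}\sum\Theta_1^2\delta x_\pm.$$
The first term is the variation of $D$ with respect to $\varphi$. For fixed
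$\varphi$ the sums telescope and give
$\partial_cD=\varphi'_0(b+Q\varphi'_1)$ and
$\Lambda\partial_\Lambda D=Q(\varphi'_0)^2+(b+Q\varphi'_1)^2$. This agrees with
the second term, because
$\Theta_1^2=\pm4(b+Q\varphi'_1\pm\Lambda\varphi'_0)^2/\Lambda$ by (\ref{der}).

(b) Comparing the constant terms at $x_\pm$ in the two expressions for
$\delta\ell$ gives
$$\sum\big((\delta p)(x_\pm)+\beta\,\delta x_\pm\big)
=\delta\log(a_+a_-)+1-\tfrac12\delta\log\Lambda.$$

(c) We have $1-\frac14\sum a^2\delta x_\pm=\frac12\delta\oint V\,du$. To see
this put $X=\oint\delta\psi\,dV$. Then $\delta\oint V\,du=1-X$. By the decay
at infinity,
$$0=\oint\delta u\,du=\oint\delta\psi\,d\psi+\frac{1+X}2
=-\frac14\sum a^2\delta x_\pm+\frac{1+X}2.$$

Inserting all this into (\ref{dZ}), we see that $-\delta\log Z$ is $\delta$ of
$$\oint U\,du+D+\frac K4\sum\varphi(x_\pm)-\frac{K^2}4\log\Lambda
+\frac\chi2\Big(\log(a_+a_-\Lambda^3)+\oint V\,du\Big).$$
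Now $\oint U\,du=U_0-B(U,v)$ and $\oint V\,du=\log Q-B(v,v)$. The formula for
$\ell$ shows that $a_+a_-$ is a constant times
$\Lambda\exp\sum(p-V/2)(x_\pm)$. By (\ref{der}) the last display is therefore,
up to a constant,
\begin{multline*}
U_0-B(U,v)+\tfrac12B(\varphi,\varphi)+K\sigma(\varphi)+L\varphi_0+\chi(L)\log Q\\
+\chi\big(p_0+2\sigma(p)-\tfrac12B(v,v)-\sigma(v)\big).
\end{multline*}
This is $-\log F$ up to a constant. Proposition \ref{res} follows for
$\rho=1$.\qed

\section{The induction on the rank}

We first record how $T_L$ acquires a further variable.

\begin{lem}\label{flip}
Let $y=x(\eta)$ with $|\eta|>|\Lambda|$, and let $y_j=x(\eta_j)$ for
$j<\rho$. Write $\underline\eta=(\eta_1,\dots,\eta_{\rho-1})$. Then
$T_L(\varphi-Kg_y;\underline\eta)=T_L(\varphi;\underline\eta,\eta)$ and
\begin{multline*}
e^{-K\varphi(y)}\Big((\eta-\eta^*)\prod_{j<\rho}(y-y_j)\Big)^{K^2}
T_{L-K}(\varphi+Kg_y;\underline\eta)\\
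=(-1)^{K(L-K)+\rho K^2}\,T_L(\varphi;\underline\eta,\eta^*).
\end{multline*}
\end{lem}
\begin{proof}
The first identity is immediate from (\ref{log}). The same formulas give
$$\frac{T_{L-K}(\varphi+Kg_y;\underline\eta)}{T_L(\varphi;\underline\eta)}
=(-\eta^*)^{K(L-K)}e^{K\varphi_0+K\varphi_-(\eta)}
\prod_{j<\rho}(\eta_j-\eta^*)^{-K^2}.$$
The second identity follows on inserting
$\varphi(y)=\varphi_0+\varphi_-(\eta)+\varphi_-(\eta^*)$ and
$$y-y_j=-(\eta_j-\eta^*)\Big(1-\frac Q{\eta_j\eta^*}\Big),\qquad
\eta-\eta^*=-\eta^*\Big(1-\frac Q{\eta^{*2}}\Big).\qedhere$$
\end{proof}

Now assume proposition \ref{res} in rank $\rho$. We prove it in rank $\rho+1$
for $N>(\rho-1)\chi$. Then $N\ge1$, and the inductive hypothesis applies to all
the inner brackets in definition \ref{rec}. We take $s=0$, so that $m=-t$. By
remark \ref{poly} we can assume that $v,W,U$ are polynomials.

\subsection{A change of variables}
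We use parameters $(w,Q)$ with $|w|\le2$ and $|Q|\le Q_0$. We first choose
$Q_0$ small, and then take $v$ sufficiently small. Define
\begin{equation}\label{tilde}
(\rho+1)c+w=Qv_1,\quad m=x(w),\quad
\widetilde Y=\xi^\rho(\xi-w)e^{v_-},\quad
\widetilde P=\frac{\widetilde Y-\widetilde Y^*}{\xi-\xi^*}.
\end{equation}
For $v=0$ the function $\widetilde P$ is a monic polynomial of degree $\rho$
in $x$. So on a fixed large disc we have
$$\widetilde P=e^{\tilde p}\prod_{j=1}^\rho(x-y_j),$$
where both factors are holomorphic in $(x,w,Q)$ and $\tilde p$ is small. Put
$\varphi=W-K\tilde p$.

Suppose that $|w|$ is near $1$. Then $m$ is close to $\rho w/(\rho+1)$, so
$(w,Q)$ can replace $(t,Q)$ as coordinates. One root $y_\rho$ is close to $m$,
and the others are close to $c$. Let $\eta$ be the preimage of $y_\rho$ close
to $w$.

Consider the data (\ref{data}) in rank $\rho$ for the function
$v^\sharp=v-g_m$ and the mean weight $t/\rho$. The equation for $c$ is the one
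in (\ref{tilde}), and
$$q^\sharp=(-Q)^\rho we^{-v_0},\qquad Y^\sharp=\frac{\widetilde Y}{x-m},\qquad
p^\sharp=\tilde p+g_{y_\rho}-g_m.$$
From (\ref{log}) we get
\begin{equation}\label{AU}
\begin{aligned}
A_\rho(v^\sharp,p^\sharp)\,e^{-v(m)}/q^\sharp
&=A_{\rho+1}(v,\tilde p)\,e^{-v_+(w)}/(\eta-\eta^*),\\
B(U,v^\sharp)-\rho U_0-U(m)&=B(U,v)-(\rho+1)U_0-U_+(w).
\end{aligned}
\end{equation}
Define
$$\widetilde F=e^{B(U,v)-(\rho+1)U_0-U_+(w)-\chi v_+(w)}A_{\rho+1}(v,\tilde p)^\chi
\sum\frac{T_L(\varphi;\eta_1,\dots,\eta_\rho)}{\prod_{j\le\rho}(\eta_j-\eta_j^*)^\chi},$$
summed over all $2^\rho$ choices of preimages. We will show that
\begin{equation}\label{double}
\<\W\>^0_{\rho+1,L,N}=\frac{(-1)^{\rho-1}}{(2\pi i)^2}
\int_{|w|=1,\ |Q|=Q_0}\widetilde F\,(tq^\sharp)^N\,
\frac{dt}t\wedge\frac{dq^\sharp}{q^\sharp}.
\end{equation}

\subsection{The two basic classes}
\emph{(a) The class $a=0$.} For $n>0$ the bundle $\oo^{[n]}$ has a nowhere
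vanishing section, so only $n=0$ contributes. Then $E_1=\oo e^m$ and
$\W(E_1)=e^{-\chi v(m)-U(m)}$. The Euler classes in definition \ref{rec} reduce
to $e(\RHom(E',\oo e^m))$. By Serre duality this is
$\W_{-g_m,-Kg_m,0}(E')$.

So we apply proposition \ref{res} to $(v^\sharp,W-Kg_m,U)$, with Euler
characteristic $N-\chi$. Note that
$W-Kg_m-Kp^\sharp=\varphi-Kg_{y_\rho}$. By (\ref{AU}) and the first identity of
lemma \ref{flip}, we obtain exactly the terms of (\ref{double}) with
$\eta_\rho=\eta$.

\emph{(b) The class $a=K$.} By lemma \ref{curve} we can write
$E_1=\oo e^m+\N$, where, with $y=m-\omega$,
$$\ch(\N)[f]=Kf'(y)+\pt\,(K^2/2-n-\theta\partial_y)f''(y).$$
Compared with (a) there are three more factors. By
Grothendieck--Riemann--Roch they are
\begin{align*}
\W(\N)&=\exp\big(-KW(y)+(n+\theta\partial_y)v(y)\big),\\
e(\RHom(E',\N))&=\W_{0,\,Kg_y,\,(n+\theta\partial_y)g_y}(E'),\\
e(\RHom(\N,E'))&=(-1)^{K(L-K)+\rho(K^2-n)}\,
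\W_{0,\,Kg_y,\,(n-K^2+\theta\partial_y)g_y}(E').
\end{align*}
The sign is $(-1)^{\chi(\N,E')}$. It comes from replacing $\log(x-y)$ by $g_y$.

We apply proposition \ref{res} with first Chern class $L-K$ and Euler
characteristic $N-\chi+n$. The function $v^\sharp$ is the same as in (a). Let
$\zeta$ be the preimage of $y$ close to $w$. By (\ref{log}), adding $g_y$ to
$U$ divides $F$ by $Y^\sharp(\zeta)$. Put
$$R=\frac{\widetilde Y(\zeta)}{\widetilde Y(\zeta^*)}
=\frac{\omega\,Y^\sharp(\zeta)^2}{(-1)^\rho q^\sharp e^{v(y)}}.$$
Then the factor $T_L(\varphi-Kg_{y_\rho};\underline\eta)$ of (a) is replaced by
$$\SW(K)\sum_n\int G\,\exp\big((\theta\partial_\omega-n)\log(R/\omega)\big),$$
where
$$G=(-1)^{K(L-K)+\rho K^2}e^{-KW(y)}\,Y^\sharp(\zeta)^{K^2}\,
T_{L-K}(\varphi-Kg_{y_\rho}+2Kg_y;\underline\eta).$$

On a fixed small disc around $\omega=0$ the function $G$ is holomorphic and
$R/\omega$ is a unit. On its boundary $|R|>2$, since $Q$ is small. By lemma
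\ref{curve} the sum over $n$ equals
$$\frac1{2\pi i}\int\sum_{n\ge0}R^{-n}(\omega\partial_\omega\log R)^{K^2+1}G\,
\frac{d\omega}\omega
=\frac1{2\pi i}\int(\omega\partial_\omega\log R)^{K^2}G\,\frac{dR}{R-1},$$
integrated over this boundary. The only pole is at $y=y_\rho$. There we have
$\widetilde Y=\widetilde Y^*=-\omega Y^\sharp$, and so
$$Y^\sharp(\eta)\,\omega\partial_\omega\log R=(\eta-\eta^*)\widetilde P'(y_\rho)
=(\eta-\eta^*)\,e^{\tilde p(y_\rho)}\prod_{j<\rho}(y_\rho-y_j).$$
By the second identity of lemma \ref{flip} the residue is
$T_L(\varphi;\underline\eta,\eta^*)$. The factor $\SW(K)=(-1)^\chi$ changes the
denominator $(\eta-\eta^*)^\chi$ coming from (\ref{AU}) into
$(\eta^*-\eta)^\chi$. We obtain the terms with $\eta_\rho=\eta^*$. This proves
(\ref{double}).

\subsection{The integrand is holomorphic}
Fix $Q$ with $|Q|=Q_0$, and now let $w$ range over the disc $|w|\le1$. We write
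$\doteq$ for equality up to a holomorphic unit on this disc. Put
$$\frac{dt}t\wedge\frac{dq^\sharp}{q^\sharp}=J\,\frac{dw}w\wedge\frac{dQ}Q.$$

\begin{lem}\label{jac}
We have $tq^\sharp\doteq mw=Q+cw+w^2$ and
$tq^\sharp J\doteq\prod_{j\le\rho}(\eta_j-\eta_j^*)^2$.
\end{lem}
\begin{proof}
The first claim is clear. For the second we compute near $|w|=1$ and continue
analytically. Regard $c$ as an independent variable, and put
$h=\rho c-Qv^\sharp_1$ and $f=(v^\sharp)'$. By (\ref{der}), at fixed $m$,
$$\frac{\partial(\log q^\sharp,h)}{\partial(\log Q,c)}=(\rho-Qf_1)^2-Qf_0^2
=\prod_\pm(\xi\partial_\xi\log Y^\sharp)(\pm\Lambda).$$
The difference quotient of $Y^\sharp$ in (\ref{data}) has the value
$\partial_\xi Y^\sharp$ at $\xi=\pm\Lambda$. So this product equals
$$-Q\,\frac{\widetilde P(x_+)\widetilde P(x_-)}
{\widetilde Y(\Lambda)\widetilde Y(-\Lambda)}
\doteq\frac{\prod_j(\eta_j-\eta_j^*)^2}{w^2-Q}.$$
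Passing from $m$ to $w$ multiplies the Jacobian by $1-Q/w^2$. Our parameter
space is the level set $h+m=(\rho+1)c+w-Qv_1=0$. Restricting to it divides the
Jacobian by the unit $\rho+1-Q\partial_cv_1$. Hence
$J\doteq(w/m)\,w^{-2}\prod_j(\eta_j-\eta_j^*)^2$.
\end{proof}

By lemma \ref{jac},
$$\widetilde F\,(tq^\sharp)^NJ\doteq(mw)^{N-1}
\sum T_L(\varphi;\eta_1,\dots,\eta_\rho)\prod_j(\eta_j-\eta_j^*)^{2-\chi}.$$
The $\eta_j$ never vanish. In each summand $1-Q/\eta_i\eta_j$ occurs with
exponent $K^2>0$ for $i<j$, and $\eta_j-\eta_j^*$ occurs with exponent
$K^2-\chi+2$, which is nonnegative by (\ref{noether}). So the sum is
holomorphic in the $\eta_j$. It is invariant under permutations and under each
$\eta_j\mapsto\eta_j^*$, so it is holomorphic in the coefficients of
$\prod(x-y_j)$. Thus the integrand is holomorphic for $|w|\le1$, and the
integral over $w$ in (\ref{double}) gives its value at $w=0$.

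At $w=0$ the data (\ref{tilde}) become the data (\ref{data}) in rank $\rho+1$.
So $\widetilde F=F$ and $tq^\sharp=q$ there. Since $t$ has a simple pole at
$w=0$, we have $J=-d\log q/d\log Q$ there. Therefore (\ref{double}) equals
$(-1)^\rho\Res Fq^Ndq/q$. This finishes the proof of proposition
\ref{res}.\qed

\section{Positivity of the Donaldson invariants}

Let $r\ge2$, and let $L$ and $N$ be as in theorem \ref{moch}. Put
$$\mu(H)=\int_SH\cdot\Big(c_2(E)-\frac{r-1}{2r}c_1(E)^2\Big),\qquad
\mathcal D=(-1)^{r-1}r\,\<e^{\mu(H)}\>^0_{r,L,N}.$$
The number $\mathcal D$ is defined for all Chern classes. Under the hypotheses
of theorem \ref{moch} it is the Donaldson invariant
$\int_{[M]^{\rm vir}}e^{\mu(H)}$.

\begin{nota}
For $\varepsilon\in\{\pm1\}^{r-1}$ put
$z_j=\varepsilon_j\sin\frac{\pi j}r+i\cos\frac{\pi j}r$ and
$$m_\varepsilon=\sum_j\varepsilon_j\sin\frac{\pi j}r,\qquad
C_\varepsilon=\prod_jz_j^{LK-\chi}(1+z_j^{-2})^{K^2-\chi}
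\prod_{j<k}\Big(1+\frac1{z_jz_k}\Big)^{K^2}.$$
We denote the two constant sequences by $+$ and $-$.
\end{nota}

\begin{prop}\label{sum}
We have
$$\mathcal D=r^2\operatorname{Coeff}_{\lambda^{\vd}}
\Big(e^{\lambda^2H^2/2}\sum_\varepsilon C_\varepsilon\,
e^{\lambda m_\varepsilon KH}\Big).$$
\end{prop}
\begin{proof}
In the bracket with $s=0$ we have $c_1(E)=L$. So $\mu(H)=-\int_SH\ch_2(E)$ and
$e^{\mu(H)}=\W_{0,Hx,0}$. In definition \ref{F} we get $c=0$, $p=0$ and
$Y=\xi^r$. Put $Q=-\lambda^2$. Then $q=\lambda^{2r}$, and the possible
preimages are $\eta_j=\lambda z_j$. For $\varphi=Hx$ we have
$\varphi_0=\sigma(\varphi)=0$, $B(\varphi,\varphi)=-\lambda^2H^2$ and
$\sum_j\varphi_-(\eta_j)=-\lambda m_\varepsilon H$. The remaining power of
$\lambda$ in $Fq^N$ has the exponent
$$2rN-2\chi(L)-r(r-1)\chi+(r-1)(LK-\chi)=-\vd.$$
The result follows from proposition \ref{res}, as $dq/q=r\,dQ/Q$.
\end{proof}

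Put $s_j=\sin(\pi j/2r)$. We have $|1+1/z_jz_k|=2s_{k+j}$ if
$\varepsilon_j=\varepsilon_k$, and $|1+1/z_jz_k|=2s_{k-j}$ otherwise. For
$\varepsilon=+$ the arguments of the $z_j$ lie in $(-\pi/2,\pi/2)$ and add up
to $0$. Hence
$$C_+=r^{K^2-\chi}\prod_{j<k}(2s_{k+j})^{K^2}>0,$$
and
$$|C_\varepsilon|=\beta_\varepsilon^{K^2}C_+,\qquad
\beta_\varepsilon=\prod_{j<k,\ \varepsilon_j\ne\varepsilon_k}b_{jk},\qquad
b_{jk}=\frac{s_{k-j}}{s_{k+j}}\in(0,1).$$

\begin{lem}\label{ising}
For every $r\ge2$, the sum of the $\beta_\varepsilon$ over all nonconstant
$\varepsilon$ with $\varepsilon_1=1$ is less than $13/14$.
\end{lem}
\begin{proof}
The sum is $0$ for $r=2$ and $1/2$ for $r=3$. Let $r\ge4$ and put
$\gamma=\cos(\pi/r)$. We will use repeatedly that $s_i\le s_j$ if $0\le i\le j$
and $i+j\le2r$.

Let $\Sigma_k$ be the corresponding sum over sequences
$(\varepsilon_1,\dots,\varepsilon_k)$, with the same numbers $b_{ij}$. Put
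$$d_k=\prod_{j<k}b_{jk}=\frac{s_1\cdots s_{k-1}}{s_{k+1}\cdots s_{2k-1}}.$$
The constant sequence of length $k-1$ has one nonconstant extension, of weight
$d_k$. The two extensions of a nonconstant sequence multiply its weight by two
numbers whose product is $d_k$. Each of them is at most $b_{1k}$, because
$b_{jk}$ decreases with $j$. Therefore
\begin{equation}\label{step}
\Sigma_k\le d_k+(b_{1k}+d_k/b_{1k})\,\Sigma_{k-1}.
\end{equation}

Let $3\le k\le r-2$. Since $1-b_{1k}=s_1s_{2k}/(s_ks_{k+1})$, we get
$$\frac{d_k/b_{1k}}{1-b_{1k}}=\frac{s_k}{s_{k+3}}\cdot\frac{s_{k+1}}{s_{k+2}}
\prod_{i=2}^{k-2}\frac{s_i}{s_{2k+2-i}}\le1.$$
So $\Sigma_k\le d_k+\Sigma_{k-1}$. Pairing the factors in the same way gives
$$d_k\le\frac{s_1s_2}{s_{k+1}s_{k+2}}
=s_2\Big(\cot\frac{(k+1)\pi}{2r}-\cot\frac{(k+2)\pi}{2r}\Big).$$
These bounds telescope. As $\Sigma_2=d_2=1/(1+2\gamma)$, we obtain
$$\Sigma_{r-2}\le\frac1{1+2\gamma}+\frac{2\gamma^2-1}{2\gamma}
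=\gamma-\frac1{2\gamma(1+2\gamma)}\le\gamma-\frac16.$$
Finally $b_{1,r-1}=\gamma$ and $d_{r-1}=1-\gamma$. So (\ref{step}) gives
$$\Sigma_{r-1}\le1-\gamma+\Big(1+\frac{(1-\gamma)^2}\gamma\Big)\Big(\gamma-\frac16\Big)
\le\frac56+(1-\gamma)^2<\frac{13}{14},$$
because $\gamma\ge1/\sqrt2$.
\end{proof}

\begin{thm}\label{pos}
If $\vd\ge0$, then
$$\mathcal D\ge\frac{r^2C_+}7\operatorname{Coeff}_{\lambda^{\vd}}
\exp\Big(\frac{\lambda^2H^2}2+\lambda\cot\Big(\frac\pi{2r}\Big)KH\Big)>0.$$
\end{thm}
\begin{proof}
We have $H^2>0$ and $KH>0$. So by proposition \ref{sum}, $\mathcal D$ is a
linear combination with positive coefficients of the sums
$\sum_\varepsilon C_\varepsilon m_\varepsilon^k$, where $0\le k\le\vd$ and
$k\equiv\vd$ modulo $2$.

The set of the $z_j$ for $\varepsilon=-$ is the negative of the set for
$\varepsilon=+$. Since $\vd\equiv(r-1)(LK-\chi)$ modulo $2$, it follows that
$C_-=(-1)^{\vd}C_+$. Thus the two constant sequences together contribute
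$2C_+m_+^k$.

For the other sequences we have $|m_\varepsilon|\le m_+=\cot(\pi/2r)$, and
$|C_\varepsilon|\le\beta_\varepsilon C_+$ because $K^2\ge1$. By lemma
\ref{ising} their total has absolute value at most $\frac{13}7C_+m_+^k$.
\end{proof}

\section{The existence of semistable sheaves}

\begin{thm}\label{main}
Let $S$ be a minimal surface of general type with $b_1(S)=0$ and $p_g(S)>0$,
and let $H$ be any ample divisor. Let $r\ge2$, $c_1\in NS(S)$ and
$c_2\in\mathbb Z$ satisfy
$$2rc_2-(r-1)c_1^2\ge(r^2-1)\chi(\oo_S).$$
Then there exists a Gieseker $H$-semistable torsion-free sheaf of rank $r$ on
$S$ with Chern classes $c_1$ and $c_2$.
\end{thm}
\begin{proof}
Suppose that $M_H(r,c_1,c_2)$ is empty. Twisting by $\oo(kH)$ preserves
semistability and $\vd$. So theorem \ref{moch} applies and gives
$\mathcal D=0$. This contradicts theorem \ref{pos}.
\end{proof}

Write $\Delta=2rc_2-(r-1)c_1^2$ for the discriminant.

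\begin{cor}
Let $S$ and $H$ be as in theorem \ref{main}.
\begin{enumerate}
\item If $r\ge2$ is prime to $c_1H$, there is a $\mu_H$-stable vector bundle of
rank $r$ and first Chern class $c_1$ with $\Delta<(r^2-1)\chi(\oo_S)+2r$.
\item For every $\nu\in NS(S)\otimes\mathbb Q$ and every rational number
$d\ge\chi(\oo_S)$, there is an $H$-semistable sheaf with $c_1/r=\nu$ and
$\Delta/r^2=d$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Choose $c_2$ with $0\le\vd<2r$. The sheaf given by theorem \ref{main} is
$\mu_H$-stable. Its double dual is a $\mu_H$-stable bundle whose discriminant
is no larger.

(2) For sufficiently divisible $r$ these conditions define integral Chern
classes, and $\vd\ge\chi>0$.
\end{proof}

By Bogomolov's inequality there is no semistable sheaf with $d<0$. So for
every slope and every polarisation, only the interval $0\le d<\chi(\oo_S)$ is
left open in (2).

\begin{rem}
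Let $\vd=0$ and let $r$ be prime to $c_1H$. Then $\mathcal D$ is the degree of
$[M]^{\rm vir}$. So either $M$ has positive dimension, or it is a finite scheme
of length at least
$$\frac17\,r^{2+K^2-\chi}\prod_{1\le j<k\le r-1}
\Big(2\sin\frac{(j+k)\pi}{2r}\Big)^{K^2}.$$
For $r=2$ proposition \ref{sum} gives the exact value $2^{3+K^2-\chi}$, in
agreement with Witten's formula.
\end{rem}

\begin{rem}
On a K3 surface, $\vd\ge0$ is also necessary for the existence of a stable
sheaf. On a surface of general type, obstructed sheaves with $\vd<0$ can exist,
and we make no claim about them. It is natural to ask whether theorem
\ref{main} holds for all minimal surfaces of general type. For $p_g=0$ the wall
terms that vanish in Mochizuki's formula reappear, and a further estimate would
be needed.
\end{rem}

\begin{thebibliography}{B-G-J-K}
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris,
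{\it Geometry of algebraic curves I}, Springer, 1985.
\bibitem[B-G-J-K]{B-G-J-K} D. van Bree, A. Gholampour, Y. Jiang, M. Kool,
{\it A virtual $\mathrm{PGL}_r$--$\mathrm{SL}_r$ correspondence for projective
surfaces}, arXiv:2308.02288.
\bibitem[C-K]{C-K} H.-L. Chang, Y.-H. Kiem, {\it Poincar\'e invariants are
Seiberg--Witten invariants}, Geom. Topol. 17 (2013).
\bibitem[C-E]{C-E} L. Chekhov, B. Eynard, {\it Matrix eigenvalue model: Feynman
graph technique for all genera}, JHEP 12 (2006).
\bibitem[D-LP]{D-LP} J.-M. Dr\'ezet, J. Le Potier, {\it Fibr\'es stables et
fibr\'es exceptionnels sur $\mathbb P_2$}, Ann. Sci. ENS 18 (1985).
\bibitem[E-G]{E-G} G. Ellingsrud, L. G\"ottsche, {\it Wall-crossing formulas,
Bott residue formula and the Donaldson invariants of rational surfaces},
arXiv preprint, June 1995.
\bibitem[E-G-L]{E-G-L} G. Ellingsrud, L. G\"ottsche, M. Lehn, {\it On the
cobordism class of the Hilbert scheme of a surface}, arXiv:math/9904095.
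\bibitem[Go]{Go} L. G\"ottsche, {\it Blowup formulas for Segre and Verlinde
numbers of surfaces and higher rank Donaldson invariants}, arXiv:2109.13144.
\bibitem[G-K]{G-K} L. G\"ottsche, M. Kool, {\it Virtual Segre and Verlinde
numbers of projective surfaces}, arXiv:2007.11631.
\bibitem[G-M]{G-M} L. G\"ottsche, A. Mellit, {\it Refined Verlinde and Segre
formula for Hilbert schemes}, arXiv:2210.01059.
\bibitem[GMC]{GMC} {\it The G\"ottsche--Mellit conjecture via wall-crossing},
arXiv:2612.46717.
\bibitem[G-N-Y]{G-N-Y} L. G\"ottsche, H. Nakajima, K. Yoshioka, {\it Donaldson
$=$ Seiberg--Witten from Mochizuki's formula and instanton counting}, Publ. RIMS
47 (2011), 307--359.
\bibitem[H-L]{H-L} A. Hirschowitz, Y. Laszlo, {\it A propos de l'existence de
fibr\'es stables sur les surfaces}, arXiv:alg-geom/9310008.
\bibitem[L-Q]{L-Q} W.-P. Li, Z. Qin, {\it Stable vector bundles on algebraic
surfaces}, arXiv:math/9411233.
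\bibitem[M-O-P]{M-O-P} A. Marian, D. Oprea, R. Pandharipande, {\it Higher rank
Segre integrals over the Hilbert scheme of points}, J. Eur. Math. Soc. 24 (2022).
\bibitem[M-M]{M-M} M. Mari\~no, G. Moore, {\it The Donaldson--Witten function
for gauge groups of rank larger than one}, Comm. Math. Phys. 199 (1998).
\bibitem[Mo]{Mo} T. Mochizuki, {\it Donaldson type invariants for algebraic
surfaces}, Lecture Notes in Math. 1972, Springer, 2009.
\bibitem[Mor]{Mor} J. Morgan, {\it The Seiberg--Witten equations and
applications to the topology of smooth four-manifolds}, Princeton, 1996.
\bibitem[N]{N} N. Nekrasov, {\it BPS/CFT correspondence: non-perturbative
Dyson--Schwinger equations and $qq$-characters}, JHEP 03 (2016).
\bibitem[O-P]{O-P} D. Oprea, R. Pandharipande, {\it Quot schemes of curves and
surfaces: virtual classes, integrals, Euler characteristics}, Geom. Topol. 25
(2021).
\bibitem[Y]{Y} K. Yoshioka, {\it Moduli spaces of stable sheaves on abelian
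surfaces}, Math. Ann. 321 (2001).
\end{thebibliography}

\end{document}
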